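\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand\Q{{\mathbb Q}}
\newcommand\C{{\mathbb C}}
\newcommand\A{{\mathbb A}}
\newcommand\p{{\mathbb P}}
\newcommand\kk{{\mathbf k}}
\newcommand\ee{{\mathbf e}}
\newcommand\NN{{\mathcal N}}
\newcommand\Sy{{\mathfrak S}}
\newcommand\Al{{\mathfrak A}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\codim}{codim}

\title[Non-equivalent planar embeddings]{Non-equivalent planar embeddings of smooth affine curves in the space}
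\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, for every integer $g\ge 8$, a complex smooth affine curve of genus $g$ with two closed embeddings into $\A^2$ whose images remain non-equivalent in $\A^3$. This answers in the negative a question of Bhatwadekar and Srinivas from 1991.
\end{abstract}

\maketitle

\section{Introduction}

Unless another ground field is specified, we work over $\C$. Curves are irreducible. Two closed embeddings of a variety into the affine space $\A^m$ are \emph{equivalent} if they differ by an automorphism of $\A^m$.

For a smooth affine curve, the number of equivalence classes depends strongly on $m$. If $m\ge4$ there is only one, by the theorem of Kaliman, Nori and Srinivas \cite{Kal91,Sri}. If $m=2$, many curves have several (see for instance \cite{AS,BFP}). For $m=3$, Blanc, Furter and Poloni knew of no curve with two classes \cite[Remark 3.3]{BFP}. Fedorov \cite{Fed} has recently proved that every non-rational curve has uncountably many. His embeddings form a family in which two branches of the curve pass through each other, as in a crossing change of a knot.

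This does not settle the case of the embeddings that look the least knotted. An embedding into $\A^3$ is called \emph{planar} if its image lies in an affine hyperplane. The following question goes back to \cite{Sri,BR}; it is recalled in \cite[Section 3]{BFP} and in \cite{FS}.

\begin{question*}[Bhatwadekar, Srinivas]
Let $\iota_1,\iota_2\colon\Gamma\to\A^2$ be closed embeddings of a smooth affine curve. Must the planar embeddings $(\iota_1,0)$ and $(\iota_2,0)$ into $\A^3$ be equivalent?
\end{question*}

The answer is yes for rational curves (\cite{BR}, \cite[Proposition 3.1]{BFP}). It is yes when $\iota_1=(x,y)$ and $\iota_2=(x,v)$ share a component, since both are then equivalent to $(x,y,v)$. It is also yes for all curves if holomorphic automorphisms of $\C^3$ are allowed (\cite[Theorem 0.1]{Kal15}, \cite[Theorem 1.1]{FS}). Our main result is that the answer is no in general, even if one only compares the images.

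\begin{theorem}\label{Thm1}
For every $g\ge8$, there exist two isomorphic smooth closed curves $\Gamma_1,\Gamma_2\subset\A^2$ of genus $g$ such that no automorphism of $\A^3$ maps $\Gamma_1\times\{0\}$ onto $\Gamma_2\times\{0\}$.
\end{theorem}

Thus the bound $m\ge4$ of Kaliman, Nori and Srinivas is optimal even for plane curves. An isomorphism between the complements of two curves in $\A^3$ extends to an automorphism of $\A^3$. Together with the holomorphic result just quoted, this gives the following.

\begin{cor}
There exist two isomorphic smooth curves in $\A^2\times\{0\}$ whose complements in $\A^3$ are biholomorphic but not isomorphic.
\end{cor}

The examples are easy to describe. Take rational functions $R$ and $S$, of degrees $n\ge5$ and $4$, which share $r\in\{2,3,4\}$ critical values and are otherwise generic. Let $C$ be the normalization of the curve $R(x)=S(u)$, and put $\tau=R(x)=S(u)$. For generic functions $y$ and $v$ on $C$, the maps $(x,y)$ and $(u,v)$ are two nodal plane models of $C$. We remove from $C$ the poles of $\tau$, and all fibres of $\tau$ that meet a node of either model. What is left embeds into $\A^2$ in two ways, with first coordinate $x$ or $u$.

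We distinguish these embeddings by the Mennicke symbol of the gradient of the equation, which is an element of $SK_1(\mathcal O(\Gamma))=\mathrm{CH}^2(\Gamma,1)$. An invariant in this group, and its detection by residues in families, already appear in \cite{Fed}, where a single residue suffices. A planar embedding has no crossing to change, and in our examples each residue is absorbed by the removed points. The main work is to show that the residues cannot all be absorbed \emph{simultaneously}. For this we control the relations that the removed points acquire in the Jacobian of $C$, along all hypersurfaces of the parameter space.

The proof uses algebraically independent parameters. It does not decide the question for curves defined over $\overline{\Q}$, nor for curves of genus $1\le g\le7$.

\medskip

Here is the plan of the paper. Section~\ref{Sec:Inv} introduces the invariant (Proposition~\ref{Prop:Inv}). Section~\ref{Sec:Fibre} deals with principal divisors on $C$ and on the Galois closure of $\tau$. In Section~\ref{Sec:Nodes} we show that a relation between the nodal fibres that holds in codimension one essentially involves at most five of them (Proposition~\ref{Prop:Five}). Theorem~\ref{Thm1} is proved in Section~\ref{Sec:Proof} (see Theorem~\ref{Thm:Main}).

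\section{An invariant of planar embeddings}\label{Sec:Inv}

In this section, $\Gamma=\Spec A$ is a smooth affine curve over an algebraically closed field $\kk$ of characteristic zero. We identify $SK_1(A)$ with $K_1(A)/A^*$ and write it additively. If $(a,b)\in A^2$ is unimodular, the \emph{Mennicke symbol} $[a,b]$ is the class of any matrix of $\GL_2(A)$ with first row $(a,b)$. It does not change if one entry is multiplied by a unit, or modified by a multiple of the other.

We recall the exact localization sequence \cite[Theorem III.6.5]{Wei}
\begin{equation}\label{eq:loc}
K_2(\kk(\Gamma))\longrightarrow\bigoplus_{p\in\Gamma}\kk^*\longrightarrow SK_1(A)\longrightarrow0,
\end{equation}
whose first map is given by the tame symbols. Let $\{p,\lambda\}$ be the image of $\lambda\in\kk^*$ placed at $p$. For $b\ne0$ we have
\begin{equation}\label{eq:menn}
[a,b]=\sum_{b(p)=0}\ord_p(b)\,\{p,a(p)\}.
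\end{equation}
Indeed, the right-hand side is the class of the multiplication by $a$ on $A/b$. On the free resolution given by $\mathrm{diag}(b,1)$, this lifts to the matrices
$\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}a&1\\bc&d\end{smallmatrix}\right)$, where $ad-bc=1$, and the second one has trivial class.

If $\iota\colon\Gamma\to\A^2$ is a closed embedding whose image has reduced equation $f(X,Y)=0$, we set
\[
\xi(\iota)=[f_X,f_Y]\in SK_1(A).
\]

\begin{proposition}\label{Prop:Inv}
Let $\iota,\iota'\colon\Gamma\to\A^2$ be closed embeddings. If $(\iota,0)$ and $(\iota',0)$ are equivalent in $\A^3$, then $\xi(\iota)=\xi(\iota')$.
\end{proposition}

\begin{proof}
Let $I$ be the kernel of the surjection $P=\kk[X,Y,Z]\to A$ given by $(\iota,0)$. By hypothesis, $P$ has a second coordinate system $X',Y',Z'$ that restricts to $(\iota',0)$. Thus
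\[
I=(f(X,Y),Z)=(f'(X',Y'),Z').
\]
Choose $\eta\in A\,dX+A\,dY$ such that $(df,\eta,dZ)$ is a basis of $\Omega_P\otimes A$. Its matrix with respect to $(dX,dY,dZ)$ has class $\xi(\iota)$. Choose $\eta'$ in the same way for the second system. The Jacobian matrix of the change of coordinates has trivial class, because $SK_1(P)=0$. Moreover, $(df,dZ)$ and $(df',dZ')$ are two bases of the direct summand $I/I^2$, which has corank one. Hence $\xi(\iota')-\xi(\iota)$ is the class of the $2\times2$ matrix relating these two bases. This class is $[a,b]$, where $a,b\in P$ satisfy $Z'=af+bZ$.

Now compute in $P/(Z')=\kk[X',Y']$. There $(f,Z)=(f')$, so $f=f'f_1$ and $Z=f'Z_1$ for a unimodular pair $(f_1,Z_1)$. From $af_1+bZ_1=0$ we get $(a,b)=h\cdot(Z_1,-f_1)$ for some $h$. The image of $h$ in $A$ is a unit, since $(a,b)$ is unimodular over $A$. Therefore $[a,b]=[Z_1,-f_1]$ comes from $SK_1(\kk[X',Y'])=0$.
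\end{proof}

\begin{lemma}\label{Lem:Plane}
Let $x\colon\Gamma\to B$ be a finite morphism onto an open subset $B\subset\A^1$, and let $y\in A$ be such that $(x,y)$ is an injective immersion. Then there is a closed embedding $\iota\colon\Gamma\to\A^2$ such that
\[
\xi(\iota)=\sum_{dx(p)=0}\ord_p(dx)\,\Big\{p,\frac{dy}{\omega}(p)\Big\}
\]
for every nowhere vanishing regular $1$-form $\omega$ on $\Gamma$.
\end{lemma}

\begin{proof}
Let $P\in\kk[x]$ have zero set $\A^1\setminus B$. The hypotheses give $A=\kk[x,1/P,y]$. Replacing $P$ by a power, we may assume that $Py$ is integral over $\kk[x]$. Put $\hat y=Py+1/P$. Then $1/P$ is integral over the ring $\kk[x,\hat y]$, which contains $P$. It therefore belongs to this ring. So $A=\kk[x,\hat y]$, and $\iota=(x,\hat y)$ is a closed embedding.

The gradient of its equation is a unit multiple of $(-d\hat y/\omega,\,dx/\omega)$, and $d\hat y\equiv P\,dy$ modulo $A\,dx$. Thus $\xi(\iota)=[dy/\omega,\,dx/\omega]$, and we apply \eqref{eq:menn}.
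\end{proof}

From now on, divisors may have rational coefficients, and $\sim$ denotes $\Q$-linear equivalence.

\begin{lemma}\label{Lem:Res}
Let $C$ be a smooth projective curve over $\kk$, and let $K$ be an algebraic closure of a finitely generated extension $F$ of $\kk$. Let $\val\colon K^*\to\Q$ be a valuation which is trivial on $\kk$ and discrete on $F$. Denote by $\Omega$ its residue field and by $s\mapsto\bar s$ the reduction map $C(K)\to C(\Omega)$. If $(\lambda_s)_{s\in C(K)}$ are the tame symbols of an element of $K_2(K(C))$, then
\[
\sum_s\val(\lambda_s)\,\bar s\sim0.
\]
\end{lemma}

\begin{proof}
After a finite extension of $F$, the element is a sum of symbols whose entries, with their zeros and poles, are defined over $F$. Let $O\subset F$ be the valuation ring. On the regular surface $C\times\Spec O$, the divisors of the tame symbols along all prime divisors add up to zero; this is the Gersten complex \cite[\S V.9]{Wei}. The section $s$ contributes $\val(\lambda_s)\bar s$, up to a positive factor independent of $s$. The special fibre contributes a principal divisor.
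\end{proof}

\section{Fibre products of two rational functions}\label{Sec:Fibre}

Fix $n\ge5$ and $r\in\{2,3,4\}$. By Riemann's existence theorem, there are maps $R,S\colon\p^1\to\p^1$ of degrees $n$ and $4$ with the following properties.
\begin{enumerate}
\item They have respectively $2n-2$ and $6$ critical values, so they are simply branched. Exactly $r$ of these values, say $t_1,\dots,t_r$, are common to both.
\item These $2n+4-r$ numbers, which we call \emph{the critical values}, are algebraically independent over $\Q$.
\end{enumerate}
Let $\kk_R$, $\kk_S$ and $\kk_0$ be the algebraic closures in $\C$ of the fields generated by the critical values of $R$, of $S$, and of both. We choose the coordinates at the source so that $R$ and $S$ are defined over $\kk_R$ and $\kk_S$ respectively, and $R(\infty)=S(\infty)=\infty$.

Let $W_R$ and $W_S$ be the Galois closures of $R$ and $S$. Their groups are $\Sy_n$ and $\Sy_4$, whose transpositions we write $(ij)$ and $(kl)'$. Let $W$ be the normalization of $W_R\times_{\p^1}W_S$. Its monodromy group surjects onto both factors of
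\[
G=\Sy_n\times\Sy_4
\]
and contains a transposition of each factor. So it is equal to $G$, and $W$ is connected. The stabilizer $G_w$ of $w\in W$ is trivial unless $w$ lies over a critical value. In that case it is generated by an element $(ij)$, $(kl)'$ or $(ij)(kl)'$, the last type occurring over $t_1,\dots,t_r$.

The curve $R(x)=S(u)$ in $\p^1\times\p^1$ is therefore irreducible. Its singularities are $r$ ordinary nodes, one over each $t_j$. Its normalization $C$ has genus
\begin{equation}\label{eq:genus}
g=3(n-1)-r,
\end{equation}
and every $g\ge8$ is obtained in this way. The functions $x$ and $u$ on $C$ have degrees $4$ and $n$. Each of their fibres contains at most one ramification point, which is simple. We put $\tau=R(x)=S(u)$, and we also write $\tau$ for the map to $\p^1=W/G$ from any quotient of $W$.

The sheets of $\tau\colon C\to\p^1$ give morphisms $s_\alpha\colon W\to C$, indexed by the pairs $\alpha=(i,k)\in\{1,\dots,n\}\times\{1,\dots,4\}$. They satisfy $s_{\gamma\alpha}(\gamma w)=s_\alpha(w)$ for $\gamma\in G$. The function $x\circ s_\alpha$ only depends on $i$, and $u\circ s_\alpha$ only depends on $k$.

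Let $V\subset\Q^n$ and $V'\subset\Q^4$ be the hyperplanes of vectors with zero sum. Let $e_i\in V$ and $e'_k\in V'$ be the orthogonal projections of the standard basis vectors. The irreducible $G$-module
\[
M=V\otimes V'
\]
consists of the $n\times4$ matrices whose rows and columns have zero sum. We equip it with the standard scalar product and put $\ee_{(i,k)}=e_i\otimes e_k'$.

Call a divisor $D$ on $C$ \emph{primitive} if $x_*D=0$ and $u_*D=0$. For $\Phi=(\Phi_\alpha)\in M$ and $w\in W$, the divisor
\[
\Phi(w)=\sum_\alpha\Phi_\alpha\,s_\alpha(w)
\]
is primitive, and $(\gamma\Phi)(\gamma w)=\Phi(w)$. The points of $C$ over $\tau(w)$ correspond to the $G_w$-orbits of indices. Hence
\begin{equation}\label{eq:kernel}
\Phi(w)=0\iff\Phi\text{ is orthogonal to }M^{G_w}.
\end{equation}
The \emph{primitive part} of a divisor $D$ is $D^\circ=(1-\frac14x^*x_*)(1-\frac1nu^*u_*)D$. This operation preserves $\sim$, and $s_\alpha(w)^\circ=\ee_\alpha(w)$.

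In the next two statements, $\Omega$ is an algebraically closed extension of $\kk_0$, and $\kk\subset\Omega$ is an algebraically closed subfield that contains $\kk_R$ but does not contain $\kk_0$.

\begin{lemma}\label{Lem:Units}
Let $\varphi\in\Omega(W)^*$. Assume that $\dv\varphi$ is $\Al_n$-invariant outside $\tau^{-1}(\p^1(\kk))$. Then $\dv\varphi$ is the sum of an $\Al_n$-invariant divisor and an $\Sy_4$-invariant divisor.
\end{lemma}

\begin{proof}
It suffices to show that $\psi=\gamma\varphi/\varphi$ is $\Sy_4$-invariant for each $\gamma\in\Al_n$, and to average over $\gamma$.

Some critical value $t_*$ of $S$ is not in $\kk$. Enlarging $\kk$, we may assume that $\Omega$ is algebraic over $\kk(t_*)$, still with $t_*\notin\kk$. The cover $W$, the action of $G$ and $\varphi$ are then defined over a finite extension $F=\kk(B)$ of $\kk(t_*)$, where $B$ is a smooth projective curve. The field $L=F(W)$ is Galois over $F(\tau)$ with group $G$. We view it as a function field of one variable over $\kk(\tau)$, and claim that $\psi$ is a unit at each of its places $\mathfrak p$.

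If $\mathfrak p$ is trivial on $F$, it is a closed point of $W_F$ where the value of $\tau$ is transcendental over $\kk$. The claim then follows from the hypothesis.

Otherwise $\mathfrak p$ lies over a point of $B(\kk)$. There is only one place of $F(W_R)$ over this point, because $F(W_R)$ is the function field of $B$ over $\kk(W_R)$. So the decomposition group of $\mathfrak p$ surjects onto $\Sy_n$. Its intersection with $\Sy_n\times1$ is thus a normal subgroup of $\Sy_n$, and it has index at most $24$. As $n\ge5$, this subgroup contains $\Al_n$. Hence $\gamma$ fixes $\mathfrak p$, which proves the claim.

It follows that $\psi$ lies in the algebraic closure $L_0$ of $\kk(\tau)$ in $L$. The extension $L_0F/F(\tau)$ has its branch points in $\p^1(\kk)$, so it is unramified over $t_*$. It is therefore fixed by all inertia groups over $t_*$, that is, by all transpositions of $\Sy_4$.
\end{proof}

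\begin{corollary}\label{Cor:Indep}
Let $D$ be a primitive divisor on $C_\Omega$ supported over $\p^1(\kk)$. If $D\sim0$, then $D=0$.
\end{corollary}

\begin{proof}
Let $a$ and $a'$ be the averaging operators of $\Al_n$ and $\Sy_4$. They commute, and both kill $s_{(1,1)}^*D$ since $D$ is primitive. By Lemma~\ref{Lem:Units}, this divisor is also killed by $(1-a)(1-a')$. So it is zero.
\end{proof}

Let $\NN$ be the set of pairs of indices of the form $\{(a,c),(b,c)\}$ with $a\ne b$; we denote such a pair by $(ab,c)$. Let $\NN'$ be the set of pairs $(i,kl)=\{(i,k),(i,l)\}$ with $k\neq l$. For $\nu=\{\alpha,\beta\}\in\NN\cup\NN'$ we put $\Phi_\nu=\ee_\alpha+\ee_\beta$. This vector spans the subspace of $M$ fixed by the stabilizer $H_\nu\subset G$ of $\nu$.

Let $\Delta_\nu$ be the reduced divisor of the points $w\in W$ with $s_\alpha(w)=s_\beta(w)$. Thus $\Delta_{(ab,c)}$ consists of the points whose stabilizer is generated by $(ab)$, or by $(ab)(kl)'$ with $c\notin\{k,l\}$. The description for $\NN'$ is symmetric.

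The next lemma provides the linear forms that will detect our invariant.

\begin{lemma}\label{Lem:Forms}
There are linear maps $f_\nu$, for $\nu\in\NN$, from the space of divisors on $W$ supported over the critical values and $\infty$ to $M$, with the following properties.
\begin{enumerate}
\item $f_\nu(w)\in M^{G_w}$, and $f_{\gamma\nu}(w)=f_\nu(w)$ for $\gamma\in G_w$. If $\tau(w)=\infty$, then $f_\nu(w)=0$.
\item $f_\nu(\Delta_\mu)=f_\mu(\Delta_\nu)$ for $\mu\in\NN$, and $f_\nu(\Delta_\mu)=0$ for $\mu\in\NN'$.
\item $\langle\Phi_\nu,f_\nu(\Delta_\nu)\rangle<0$.
\item If $D\sim0$, then $f_\nu(D)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For subsets $A\subset\{1,\dots,n\}$ and $A'\subset\{1,\dots,4\}$, put
\[
\Theta(A)=\epsilon_{|A|}\sum_{i\in A}e_i,\qquad
\Theta'(A')=\epsilon'_{|A'|}\sum_{k\in A'}e'_k,
\]
where
\[
\epsilon_2=(n-3)(n-4),\quad\epsilon_3=4-n,\quad\epsilon_4=2,\qquad\epsilon'_2=1,\quad\epsilon'_3=-2.
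\]
For $\nu=(ab,c)$, we define
\[
f_\nu(w)=\Theta(\{a,b,i,j\})\otimes\Theta'(\{c,k,l\})\quad\text{if $G_w$ is generated by $(ij)(kl)'$},
\]
and $f_\nu(w)=0$ at all other points. Assertion (1) is clear.

For every $i$, we have
\begin{equation}\label{eq:theta}
\sum_{j\ne i}\Theta(\{a,b,i,j\})=0.
\end{equation}
Indeed, the sum equals $(\epsilon_2+(n-3)\epsilon_3)(e_a+e_b)$ if $i\in\{a,b\}$, and $(2\epsilon_3+(n-4)\epsilon_4)(e_a+e_b+e_i)$ otherwise. We also have
\begin{equation}\label{eq:thetaprime}
\sum_{\{k,l\}\not\ni c'}\Theta'(\{c,k,l\})=
\begin{cases}-2e'_c&\text{if }c'=c,\\ e'_c+e'_{c'}&\text{if }c'\ne c.\end{cases}
\end{equation}
Summing over $i$ and over $c'$, we see that the sum of $\Theta(\{a,b,i,j\})$ over all pairs $\{i,j\}$ vanishes, and so does the sum of $\Theta'(\{c,k,l\})$ over all pairs $\{k,l\}$. Consequently, $f_\nu$ kills all $\Al_n$-invariant divisors and all $\Sy_4$-invariant divisors.

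Let $\delta>0$ be the number of fixed points of $(ij)(kl)'$, which does not depend on the indices. For $\mu=(ij,c')$, the vector $f_\nu(\Delta_\mu)$ is the tensor product of $\delta\,\Theta(\{a,b,i,j\})$ with \eqref{eq:thetaprime}. This is symmetric in $\nu$ and $\mu$, and equals $-2\delta\epsilon_2\Phi_\nu$ for $\mu=\nu$. For $\mu=(i,kl)$, the vector $f_\nu(\Delta_\mu)$ has the factor $\sum_{\{j,j'\}\not\ni i}\Theta(\{a,b,j,j'\})$. This is the sum over all pairs minus \eqref{eq:theta}, so it is zero. Since $\epsilon_2>0$, we obtain (2) and (3).

To prove (4), choose a critical value $t_*$ of $S$ that is not critical for $R$. Let $\kk$ be the algebraic closure of the field generated by all other critical values, and put $F=\kk\kk_S$. The cover $W$ and the action of $G$ are defined over $F$, so $f_\nu$ is invariant under $\Gal(\kk_0/F)$. Averaging, we may assume that $D$ is invariant under this group.

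The fibre of $W$ over $t_*$ is the product of the fibres of $W_R$ and $W_S$, and $\Gal(\kk_0/F)$ fixes the second one pointwise. Let us check that it is transitive on the first. The splitting field of this fibre over $\kk(t_*)$ is a copy of $\kk(W_R)$. Let $t$ be a critical value of $R$ that is not critical for $S$. The inertia groups of the splitting field over the place $t_*=t$ generate $\Sy_n$. On the other hand, $F/\kk(t_*)$ is unramified at this place: it is a union of covers defined over the algebraic closure of the field generated by the five other critical values of $S$, and this closure does not contain $t$. So the splitting field meets $F$ in $\kk(t_*)$, which gives the transitivity.

The part of $D$ over $t_*$ is therefore $\Sy_n$-invariant, and the rest of $D$ lies over $\p^1(\kk)$. Lemma~\ref{Lem:Units} now gives $f_\nu(D)=0$.
\end{proof}

\section{Relations between the nodal fibres}\label{Sec:Nodes}

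Let $d$ be a large integer and let $U=H^0(C,\mathcal O(d\,\tau^*\infty))$, viewed as an affine space over $\kk_0$. We take $d$ so large that the restriction of sections to the subscheme $\tau^*A$ is surjective, for every effective divisor $A$ on $\p^1$ of degree at most $100$.

For $\nu=\{\alpha,\beta\}\in\NN\cup\NN'$ and $v\in U$, the difference $v\circ s_\alpha-v\circ s_\beta$ is a section $\sigma_\nu(v)$ of $\mathcal O_W(L_\nu)$, where
\[
L_\nu=d\,\tau^*\infty-\Delta_\nu.
\]

We state the results of this section for $\NN$ and the function $u$. \emph{They hold, with the same proofs, for $\NN'$ and the function $x$}; the corresponding objects will carry a prime.

The quotients $W/H_\nu$, for $\nu\in\NN$, are identified with a single curve $Y$. Its points are the effective divisors of degree two contained in a fibre of $u$, and the quotient map is $\pi_\nu(w)=s_\alpha(w)+s_\beta(w)$. We have $\pi_\mu(w)=\pi_\nu(w)$ if and only if $\mu\in G_w\nu$.

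If $\sigma_\nu(v)\ne0$, its zero divisor is $\pi_\nu^*N(v)$, where $N(v)$ moves in a linear system on $Y$. Away from the poles of $\tau$, the support of $N(v)$ consists of the length two subschemes of $C$ on which $(u,v)$ is constant. We take $d$ large enough for the degree $m$ of $N(v)$ to exceed $100n^2$. Note that a fibre of $\tau\colon Y\to\p^1$ has at most $2n^2$ points.

Here are local equations for $N(v)$. Let $\zeta$ be a local parameter on the $u$-line. The branches of $v$ are power series $v_i(\zeta)$, except for two branches $v_+(\zeta)\pm\sqrt\zeta\,v_-(\zeta)$ if the fibre of $u$ is ramified. (Over $\tau=\infty$, one replaces $v$ by $v/\tau^d$.) At the points of $Y$ in this fibre, the equations are
\[
v_i-v_j,\qquad v_++\sqrt\zeta\,v_--v_j,\qquad v_-,
\]
and the local parameters are $\zeta$, $\sqrt\zeta$ and $\zeta$ respectively. This shows the following.
\begin{itemize}
\item[(a)] Every effective divisor of degree at most $2$ on $Y$ imposes independent conditions on $U$.
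\item[(b)] So do the divisors $4q$ and $2q+2q'$, if $q$ and $q'$ lie over a non-critical value.
\end{itemize}

Let $\kk\subset\Omega$ be algebraically closed extensions of $\kk_0$, and let $v\in U(\Omega)$. We put $\codim_\kk v=\dim U-\trdeg_\kk\kk(v)$. The kernel of $\sigma_\nu$ has codimension at least $100$, so $N(v)$ is defined in all the situations below. For $t\in\p^1(\Omega)$, take the part of $N(v)$ over $t$ and truncate its multiplicities at $4$. Let $\rho_t(v)$ be the number of conditions that this divisor imposes on $U$. For every set $T\subset\p^1(\Omega)$ of at most $20$ values,
\begin{equation}\label{eq:count}
\sum_{t\in T}\rho_t(v)\le\trdeg_\kk\kk(T)+\codim_\kk v.
\end{equation}
Indeed, by the choice of $d$, the conditions over distinct values of $T$ are independent. So $v$ lies in a linear subspace of codimension $\sum\rho_t(v)$, defined over the algebraic closure of $\kk(T)$. The same inequality holds for a point $(y,v)$ of $U\times U$, with $\rho'_t(y)+\rho_t(v)$ in place of $\rho_t(v)$.

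Let $\kappa$ be the primitive part of the sum of the $2r$ points of $C$ lying over the nodes of $R(x)=S(u)$. Its part over $t_j$ is $\Phi_{(12,1)}(w)$, for a point $w$ over $t_j$ fixed by $(12)(12)'$. By \eqref{eq:kernel}, \emph{this part is non-zero for every $j$}.

For the rest of the section, we fix $\nu\in\NN$ and write $N(v)=\sum_{i=1}^m\pi_\nu(z_i)$ with $z_i\in W(\Omega)$. There is always one relation between the fibres through these points.

\begin{lemma}\label{Lem:Trace}
We have $\sum_i\Phi_\nu(z_i)\sim\kappa+D_\infty$, where $D_\infty$ is primitive and supported over $\infty$.
\end{lemma}

\begin{proof}
The function $x$ belongs to $U$, so $N(v)\sim N(x)$. Away from $\tau=\infty$, the divisor $N(x)$ is the reduced sum of the $r$ points of $Y$ given by the nodes of $(x,u)$. Apply the natural correspondence from $Y$ to $C$, and take primitive parts.
\end{proof}

\begin{proposition}\label{Prop:Five}
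Assume that $\codim_\kk v\le1$. Let $\Phi_1,\dots,\Phi_m\in M$ be such that $\sum_i\Phi_i(z_i)\sim D_0$, for a divisor $D_0$ defined over $\kk$. Then there is a unique $c\in\Q$ such that $\Phi_i=c\,\Phi_\nu$ for all $z_i$ outside some set of at most five fibres of $\tau$.
\end{proposition}

\begin{proof}
By \eqref{eq:count}, we have $\rho_t(v)\le2$ for all $t$, and $\rho_t(v)\le1$ if $t$ is critical. By (a) and (b), the multiplicities of $N(v)$ are at most $2$. Ten fibres thus account for at most $40n^2<m$ indices, which gives the uniqueness.

Suppose that, for four distinct indices, the values $\tau(z_i)$ are algebraically dependent over $\kk$. Then the set $T_1$ of these values satisfies $\sum_{t\in T_1}\rho_t(v)\ge\trdeg_\kk\kk(T_1)+1$; if two of the values coincide, this follows from (a). By \eqref{eq:count}, two such sets cannot be disjoint. We may therefore discard at most four fibres so that any four of the remaining indices, which we call \emph{free}, give a generic point of $W^4$ over $\kk$.

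\smallskip
\emph{Claim: there are no four distinct free indices, say $1,2,3,4$, with $\Phi_1\ne\Phi_2$ and $\Phi_3\ne\Phi_4$.}
\smallskip

The claim implies that the $\Phi_i$ with $i$ free are all equal to one vector $\Phi$, with at most one exception. For $\gamma\in H_\nu$, we may replace $(z_i,\Phi)$ by $(\gamma z_i,\gamma\Phi)$ for two of these indices without changing the hypotheses. The claim then gives $\gamma\Phi=\Phi$. So $\Phi\in\Q\Phi_\nu$, and the proposition follows.

To prove the claim, suppose that such indices exist. We may assume that the $\Phi_i$ have integer entries, so that they define morphisms from $W$ to the Jacobian $J$ of $C$, and that $\sum\Phi_i(z_i)\in J(\kk)$. Let $\Pi$ be the projective space of the divisors $N(\cdot)$, which is a subvariety of the symmetric power $Y^{(m)}$. Consider
\[
B=\Pi\times_{Y^{(m)}}W^m\subset W^m,\qquad
\theta\colon B\to J,\quad(w_i)\mapsto\sum\Phi_i(w_i).
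\]
The scheme $B$ is finite over $\Pi$. Let $X\subset B$ be the closure over $\kk$ of the point $(z_i)$. Then $\dim X\ge\dim\Pi-1$, the map $\theta$ is constant on $X$, and $X$ surjects onto the first four factors $W^4$. We will find a point of $X$ where $B$ is smooth of dimension $\dim\Pi$ and $d\theta$ has rank at least $2$. This is a contradiction.

Let $\Psi\in M$ be non-zero with integer entries. Then the tangent directions of $\Psi\colon W\to J$ span the Lie algebra of $J$. Indeed, let $\omega\ne0$ be a holomorphic $1$-form on $C$. The vectors $\Psi$ with $\sum\Psi_\alpha s_\alpha^*\omega=0$ form a $G$-submodule of $M$. For $\Psi=\ee_\beta$ this sum equals $s_\beta^*\omega\neq0$, because the traces of $\omega$ by $x$ and $u$ vanish. So the submodule is zero.

We can thus choose $w,w'\in W(\kk)$, over distinct non-critical values $t,t'$, such that the derivatives of $\Phi_1-\Phi_2$ at $w$ and of $\Phi_3-\Phi_4$ at $w'$ are linearly independent. Let $b$ be a geometric generic point of a component of the fibre of $X$ over $(w,w,w',w')$. This component has dimension at least $\dim\Pi-5$. So the image of $b$ in $\Pi$ is a divisor $D=N(v_0)$ with $\codim_\kk v_0\le5$.

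Now $\rho_t(v_0),\rho_{t'}(v_0)\ge2$ and $t,t'\in\p^1(\kk)$. Inequality \eqref{eq:count} then has three consequences. We have $\rho_{t''}(v_0)\le3$ for every value $t''$. We have $\rho_{t''}(v_0)\le1$ if $t''$ is critical. Finally, apart from $t$ and $t'$, at most one value met by $D$ is critical or carries a multiple point of $D$.

Let $D^-$ be obtained from $D$ by lowering by one the multiplicity of each point over a non-critical value. By the above, together with (a) and (b), $D^-$ lies in at most three fibres of $\tau$ and has degree at most $2$ in each. So it imposes independent conditions on $U$.

The tangent space to $Y^{(m)}$ at $D$ is $H^0(\mathcal O_D(D))$, and we have just seen that the tangent space to $\Pi$ surjects onto its quotient $H^0(\mathcal O_{D^-}(D))$. If $q\in D$ lies over a non-critical value, $\pi_\nu$ is \'etale over $q$. Moving one coordinate of $b$ over $q$ then yields the line of sections that vanish on $D-q$. These lines span the kernel of $H^0(\mathcal O_D(D))\to H^0(\mathcal O_{D^-}(D))$. Hence $W^m\to Y^{(m)}$ is transversal to $\Pi$ at $b$, and $B$ is smooth of dimension $\dim\Pi$ at $b$.

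Let $\partial$ and $\partial'$ be non-zero tangent vectors at $w$ and $w'$. The vectors $(\partial,-\partial,0,\dots,0)$ and $(0,0,\partial',-\partial',0,\dots,0)$ are killed by the map to $Y^{(m)}$, so they are tangent to $B$ at $b$. Their images under $d\theta$ are independent, by the choice of $w$ and $w'$. This proves the claim.
\end{proof}

\section{Two non-equivalent planar embeddings}\label{Sec:Proof}

Choose $y,v\in U(\C)$ whose coordinates, taken together, are algebraically independent over $\kk_0$. Let $K_0\subset K$ be the algebraic closures in $\C$ of $\kk_0(y)$ and $\kk_0(y,v)$. Put
\[
T_y=\tau(N'(y))\subset\p^1(K_0),\qquad T_v=\tau(N(v))\subset\p^1(K).
\]
By \eqref{eq:count}, the divisors $N'(y)$ and $N(v)$ are reduced, and $\tau$ is injective on each of them. Moreover, $T_y$ avoids $\p^1(\kk_0)$ and $T_v$ avoids $\p^1(K_0)$. We define
\[
\Sigma=\tau^{-1}(T_y\cup T_v\cup\{\infty\})\subset C,\qquad\Gamma=C\setminus\Sigma.
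\]
The set $\Sigma$ is a union of fibres of $x$, and also a union of fibres of $u$. The maps $(x,y)$ and $(u,v)$ are injective immersions on $\Gamma$. Lemma~\ref{Lem:Plane} therefore gives two closed embeddings into $\A^2$, defined over $K$:
\[
\iota_1=\Big(x,\ P(x)\,y+\frac1{P(x)}\Big),\qquad
\iota_2=\Big(u,\ Q(u)\,v+\frac1{Q(u)}\Big).
\]
In view of \eqref{eq:genus}, the following statement implies Theorem~\ref{Thm1}.

\begin{thm}\label{Thm:Main}
No automorphism of $\A^3$ maps $\iota_1(\Gamma)\times\{0\}$ onto $\iota_2(\Gamma)\times\{0\}$.
\end{thm}

\begin{proof}
Suppose that there is one. Once we bound its degree and the degree of its inverse, its existence is expressed by polynomial equations over $K$. By the Nullstellensatz, we may assume that it is defined over $K$.

\medskip
\emph{Step 1: residues.}
By Proposition~\ref{Prop:Inv}, we have $\xi(\iota_2)=\varphi^*\xi(\iota_1)$ for some automorphism $\varphi$ of $\Gamma_K$. The curve $C\setminus\tau^{-1}(T_y\cup\{\infty\})$ embeds into the plane over $K_0$, by Lemma~\ref{Lem:Plane}. So it carries a nowhere vanishing $1$-form $\omega$ defined over $K_0$, and we use this form to compute both invariants.

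We find that $\varphi^*\xi(\iota_1)$ is a sum of symbols $\{p,\lambda\}$ with $\lambda\in K_0^*$. Modulo such symbols,
\[
\xi(\iota_2)\equiv\sum_{p\in\mathcal R}\{p,\ell_p(v)\}.
\]
Here $\mathcal R\subset\Gamma$ is the set of ramification points of $u$, and the linear form $\ell_p$ on $U$ is the derivative at $p$ with respect to a local parameter defined over $\kk_0$. By \eqref{eq:loc}, there is an element of $K_2(K(C))$ whose tame symbol lies in $\ell_p(v)^{-1}K_0^*$ at each $p\in\mathcal R$, and in $K_0^*$ at all other points of $\Gamma$. Let $\lambda_s$ be its tame symbol at $s\in\Sigma$.

Call a valuation $\val\colon K^*\to\Q$ \emph{admissible} if its restriction to $K_0(v)$ is the order along a prime divisor $Z$ of $U_{K_0}$. Its residue field $\Omega$ is an algebraic closure of $K_0(Z)$, and the reduction $\bar v\in U(\Omega)$ is a generic point of $Z$. For every admissible valuation, Lemma~\ref{Lem:Res} gives
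\begin{equation}\label{eq:res}
\sum_{s\in\Sigma}\val(\lambda_s)\,\bar s\ \sim\ \sum_{p\in\mathcal R}\val(\ell_p(v))\,p.
\end{equation}
The conjugates of our element of $K_2(K(C))$ under $\mathcal G=\Gal(K/\kk_0(y,v))$ have the same properties. After averaging, we may assume that \eqref{eq:res} holds with $\lambda_s\in K^*\otimes\Q$ and $\lambda_{\gamma s}=\gamma\lambda_s$ for all $\gamma\in\mathcal G$.

For $z\in W(K)$ over $T_y\cup T_v$, we put
\[
\Lambda(z)=\sum_\alpha\ee_\alpha\otimes\lambda_{s_\alpha(z)}\in M\otimes K^*.
\]
The map $\Lambda$ is equivariant for both $G$ and $\mathcal G$.

\medskip
\emph{Step 2: the relation \eqref{eq:res} splits into fibres.}
Fix $\nu\in\NN$ and $\nu'\in\NN'$, and write $N(v)=\sum\pi_\nu(z_i)$ and $N'(y)=\sum\pi_{\nu'}(z'_j)$. Fix an admissible valuation and put
\[
\Phi_i=\val\Lambda(z_i),\qquad\Psi_j=\val\Lambda(z'_j),\qquad
D_Z=\sum_{p\in\mathcal R}\val(\ell_p(v))\,p^\circ.
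\]
By (a), the hyperplanes $\{\ell_p=0\}$ are distinct. So $D_Z=p^\circ$ if $Z=\{\ell_p=0\}$, in which case the point $2p$ of $Y$ belongs to $N(\bar v)$. For all other $Z$ we have $D_Z=0$. The primitive part of \eqref{eq:res} reads
\[
\sum_i\Phi_i(\bar z_i)+\sum_j\Psi_j(z'_j)+D_\infty\sim D_Z,
\]
where $D_\infty$ stands, here and below, for a primitive divisor supported over $\infty$.

The point $(y,\bar v)$ has codimension one in $U\times U$ over $\kk_0$. We can thus apply Proposition~\ref{Prop:Five} twice: to $\bar v$ over $K_0$, and to $y$ over the algebraic closure of $\kk_0(\bar v)$. In each case, the other terms of the relation are defined over the field considered. We obtain two numbers $c,c'\in\Q$, and Lemma~\ref{Lem:Trace} yields
\begin{equation}\label{eq:short}
\sum_i(\Phi_i-c\Phi_\nu)(\bar z_i)+\sum_j(\Psi_j-c'\Phi_{\nu'})(z'_j)+(c+c')\kappa+D_\infty-D_Z\sim0.
\end{equation}
The two sums and $D_Z$ are supported over a set $T$ of at most $11$ values, each of which is met by $N(\bar v)$ or $N'(y)$. Inequality \eqref{eq:count} for the pair $(y,\bar v)$ gives
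\begin{equation}\label{eq:T}
\trdeg_{\kk_0}\kk_0(T)\ge|T|-1.
\end{equation}

Let $\kk\subset\Omega$ be the algebraic closure of $\kk_R(T)$. It does not contain $\kk_0$. Otherwise, since $\kk_0$ has transcendence degree $6-r\ge2$ over $\kk_R$, we would get $|T|\ge2+(|T|-1)$. The left-hand side of \eqref{eq:short} is primitive and supported over $\p^1(\kk)$. By Corollary~\ref{Cor:Indep}, it is the zero divisor.

By \eqref{eq:T}, the set $T$ contains at most one critical value. As $r\ge2$, some $t_j$ is not in $T$. Looking over this value, we get $c+c'=0$. Hence, for every $t\in\p^1(\Omega)$ outside $T_y\cup\{\infty\}$, we have an equality of divisors
\begin{equation}\label{eq:fibre}
\sum_{\tau(\bar z_i)=t}(\Phi_i-c\Phi_\nu)(\bar z_i)=D_Z|_t,
\end{equation}
where $D_Z|_t$ is the part of $D_Z$ over $t$.

By the uniqueness in Proposition~\ref{Prop:Five} and the equivariance of $\Lambda$, the number $c=c_Z$ only depends on the $\mathcal G$-orbit of $Z$. It vanishes for almost all $Z$. So $\sum c_ZZ$ is the divisor of some $h\in\kk_0(y,v)^*\otimes\Q$. Each $z\in W(K)$ over $T_v$ is a zero of $\sigma_\mu(v)$ for exactly one $\mu\in\NN$, and we replace $\Lambda(z)$ by $\Lambda(z)-\Phi_\mu\otimes h$. This preserves the equivariance, and \eqref{eq:fibre} now holds with $c=0$ for every admissible valuation.

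\medskip
\emph{Step 3: the divisor of $\Lambda$.}
For $\nu\in\NN$, let $I_\nu\subset W\times U$ be the zero locus of $\sigma_\nu$. By (a), it is a vector bundle over $W$. The projection $I_\nu\to U$ is proper, and it is finite outside a subset of $I_\nu$ of codimension at least two. Its geometric generic fibre consists of the zeros $z$ of $\sigma_\nu(v)$. Since $\Lambda$ is $\mathcal G$-equivariant, there is an element
\[
\Lambda_\nu\in M\otimes\kk_0(y)(I_\nu)^*
\]
whose value at each of these points $(z,v)$ is $\Lambda(z)$. For a prime divisor $E$ of $I_\nu$ over $K_0$, we put $o_\nu(E)=\ord_E\Lambda_\nu\in M$. We have $o_{\gamma\nu}(\gamma E)=\gamma\,o_\nu(E)$ for $\gamma\in G$.

Such an $E$ maps onto a prime divisor $Z$ of $U_{K_0}$. Choose an admissible valuation over $Z$, and $w\in W(\Omega)$ such that $(w,\bar v)$ is a generic point of $E$. Let $\mu\in\NN$. If $E\not\subset I_\mu$, no zero of $\sigma_\mu(v)$ reduces to $w$. If $E\subset I_\mu$, let $\varepsilon$ be the ramification index of $I_\mu\to U$ along $E$. Then exactly $\varepsilon$ zeros $z$ of $\sigma_\mu(v)$ reduce to $w$, and each of them satisfies $\val\Lambda(z)=o_\mu(E)/\varepsilon$.

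The $z_i$ represent the $G$-orbits in $W(K)$ over $T_v$, and these orbits are free. So, for $t=\tau(w)$, the left-hand side of \eqref{eq:fibre} equals $\frac1{|G_w|}\sum_{\bar z=w}(\val\Lambda(z))(w)$. We obtain
\begin{equation}\label{eq:orders}
\frac1{|G_w|}\Big(\sum_{\mu\,:\,E\subset I_\mu}o_\mu(E)\Big)(w)=D_Z|_{\tau(w)}
\qquad\text{if }\tau(w)\notin T_y\cup\{\infty\}.
\end{equation}
We distinguish three cases.

\smallskip
(i) \emph{$E$ dominates $W$.} Then $\tau(w)\notin\p^1(K_0)$, so $G_w$ is trivial and $D_Z|_{\tau(w)}=0$. By \eqref{eq:kernel} and \eqref{eq:orders},
\begin{equation}\label{eq:horizontal}
\sum_{\mu\,:\,E\subset I_\mu}o_\mu(E)=0.
\end{equation}

\smallskip
(ii) \emph{$E$ is the fibre of $I_\nu$ over $w\in W(K_0)$, with $\tau(w)\notin T_y\cup\{\infty\}$.} For a fibre, we write $o_\nu(w)$ instead of $o_\nu(E)$. By (a), we have $E\subset I_\mu$ if and only if $\mu\in G_w\nu$. By equivariance, the divisor $o_\mu(w)(w)$ is the same for all these $\mu$.

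If $w\notin\Delta_\nu$, then $D_Z=0$ by (a), and so $o_\nu(w)(w)=0$. In particular, $o_\nu(w)=0$ if $\tau(w)$ is not critical. If $w\in\Delta_\nu$, then $\pi_\nu(w)=2p$ with $p\in\mathcal R$, and $Z=\{\ell_p=0\}$. The group $G_w$ has order two and fixes $\nu$. So $o_\nu(w)(w)=2p^\circ=\Phi_\nu(w)$.

By \eqref{eq:kernel} and Lemma~\ref{Lem:Forms}(1), for every $w$ over a critical value we get
\begin{equation}\label{eq:vertical}
\langle o_\nu(w),f_\nu(w)\rangle=
\begin{cases}\langle\Phi_\nu,f_\nu(w)\rangle&\text{if }w\in\Delta_\nu,\\0&\text{otherwise.}\end{cases}
\end{equation}
This also holds over $\infty$, where $f_\nu(w)=0$.

\smallskip
(iii) \emph{$E$ is the fibre over a point $w$ with $\tau(w)\in T_y$.} These points form the disjoint union of the reduced zero divisors of the sections $\sigma_\mu(y)$, for $\mu\in\NN'$. The zero divisor of $\sigma_\mu(y)$ is linearly equivalent to $L_\mu$. It is a single $\mathcal G$-orbit, since the zero locus of $\sigma_\mu$ in $W\times U$ is irreducible. So $o_\nu(w)$ takes a constant value $o_{\nu\mu}$ on it.

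\medskip
\emph{Step 4: the contradiction.}
Let $\mathcal E$ be the set of the divisors $E$ of type (i) that lie in at least two of the $I_\nu$, $\nu\in\NN$. By \eqref{eq:horizontal}, the other divisors of type (i) do not occur in $\dv\Lambda_\nu$.

Let $E\in\mathcal E$ lie in $I_\nu$ and $I_\mu$, with $\mu\neq\nu$. View $\sigma_\nu$ and $\sigma_\mu$ as families of linear forms on $U$, parametrized by $W$. Let $B_{\nu\mu}=B_{\mu\nu}$ be the zero divisor on $W$ of $\sigma_\nu\wedge\sigma_\mu$. By (a), it is supported on the points $w$ with $\mu\in G_w\nu$. The divisor of $\sigma_\mu$ on $I_\nu$ is the sum of $E$ and the pull-back of $B_{\nu\mu}$. Thus the class of $E$ in $\Pic(I_\nu)=\Pic(W)$ is $L_\mu-B_{\nu\mu}$.

By Lemma~\ref{Lem:Forms}(4), the vector $f_\nu(L_\mu-B_{\nu\mu})$ does not depend on the choice of $\mu$. By parts (1) and (2) of the same lemma, it is symmetric in $\nu$ and $\mu$. So it depends only on $E$, and we denote it by $f(E)$.

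The divisor of $\Lambda_\nu$ is trivial in $M\otimes\Pic(I_\nu)$. By Step 3, this means that
\[
\sum_w o_\nu(w)\otimes w+\sum_{\mu\in\NN'}o_{\nu\mu}\otimes L_\mu
+\sum_{E\in\mathcal E,\ E\subset I_\nu}o_\nu(E)\otimes(L_{\mu(E)}-B_{\nu\mu(E)})\ \sim\ 0
\]
on $W$. Here $w$ runs through the points over the critical values and $\infty$, and $\mu(E)\ne\nu$ is any index with $E\subset I_{\mu(E)}$.

We apply the linear form $\Phi\otimes D\mapsto\langle\Phi,f_\nu(D)\rangle$, which gives zero by Lemma~\ref{Lem:Forms}(4). The first sum is evaluated by \eqref{eq:vertical}, and the second contributes nothing by Lemma~\ref{Lem:Forms}(1) and (2). Therefore
\[
\langle\Phi_\nu,f_\nu(\Delta_\nu)\rangle+\sum_{E\in\mathcal E,\ E\subset I_\nu}\langle o_\nu(E),f(E)\rangle=0.
\]
Finally we sum over $\nu\in\NN$. The terms attached to each $E$ cancel by \eqref{eq:horizontal}, and we are left with
\[
\sum_{\nu\in\NN}\langle\Phi_\nu,f_\nu(\Delta_\nu)\rangle=0.
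\]
This contradicts Lemma~\ref{Lem:Forms}(3).
\end{proof}

\end{document}
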